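\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Heis}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ML}{M_{\mathsf{L}}}
\newcommand{\MH}{M_{\mathsf{H}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\newtheorem{lem}{Lemma}
\newtheorem{defn}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{fact}[lem]{Fact}

\title{Positive Ricci Curvature Without Bi-Lipschitz Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every complete Riemannian manifold of nonnegative sectional curvature embeds into Euclidean space with bi-Lipschitz distortion bounded in terms of its dimension. Zolotov, who proved this, asked whether nonnegative Ricci curvature is enough.

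We show that it is not. For every $n\ge 6$ we construct a complete metric of positive Ricci curvature on $\R^n$ that has no bi-Lipschitz embedding into Hilbert space, and metrics of positive Ricci curvature on $S^{n-3}\times S^3$ whose Euclidean distortion is arbitrarily large. In higher dimensions we also rule out $L_p$ for $1\le p<4$. The obstruction is a tradeoff between variance and sensitivity to shifts, like the one that governs integer-valued noise in differential privacy. The discrete Gaussian meets this tradeoff, and we use it to determine the exact order of growth of the distortion in one of our examples.
\end{abstract}

\begin{small}
\tableofcontents
\end{small}

\section{Introduction}

The \emph{Euclidean distortion} $c_2(M)$ of a metric space $(M,d)$ is the infimum of those $D$ for which some map $f$ into Hilbert space satisfies $d(p,q)\le\|f(p)-f(q)\|\le D\cdot d(p,q)$ for all $p,q\in M$. A basic problem in metric geometry is to find natural conditions that bound it. The doubling condition does not, as the Heisenberg group shows \cite{Pan89,Sem96}.

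Bounds on sectional curvature do. Eriksson-Bique \cite{EB18} embedded bounded subsets of manifolds with two-sided curvature bounds, and Zolotov \cite{Zol19} removed the upper bound. In particular, a complete $n$-manifold of nonnegative sectional curvature embeds into $\R^{N(n)}$ with distortion $D(n)$, no matter how collapsed it is. Eriksson-Bique suggested that a lower bound on Ricci curvature might suffice, and Zolotov stated the following problem \cite[Question 13]{Zol19}.
\begin{quote}
\emph{Given $n$, are there $N$ and $D$ such that every complete Riemannian $n$-manifold with $\Ric\ge0$ embeds into $\R^N$ with distortion at most $D$?}
\end{quote}
There were reasons to expect so. These manifolds are uniformly doubling, and their limits are rectifiable \cite{CC00}, so the differentiation argument that excludes the Heisenberg group does not apply to them directly.

We answer the question in the negative, using an uncertainty principle that resembles a bound in the analysis of the discrete Gaussian by Canonne, Kamath, and Steinke \cite{CKS20}. Noise that barely changes under a shift must have large variance, and they show that the discrete Gaussian essentially attains this bound on the integers. In our manifolds, the Fourier coefficients of a Lipschitz map behave like such noise. One derivative of the map controls their sensitivity to shifts, and another controls their variance. The tradeoff then charges the map a small amount at every scale. The manifolds have the following form.

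\begin{defn}[Twisted Metric]\label{defn:twisted}
Let $k\ge2$, $m\in\{1,2\}$, and $\gamma\in(0,1)$. Write points of $\R^{k+1}\times\R^m\times\R^m\times\R$ as $(r\omega,x,y,z)$, with $r\ge0$ and $\omega\in S^k$. Set $t=\frac12\log(1+r^2)$ and $h=re^{-\gamma t}$. A \emph{twisted metric} is
\begin{equation}\label{eq:metric}
\dd r^2+h^2g_{S^k}+a^2\left(|\dd x|^2+|\dd y|^2\right)+c^2(\dd z-\A)^2,
\end{equation}
where $a\in[1,2]$ and $c\in(0,1]$ are smooth nonincreasing functions of $t$, and $\A$ is a smooth one-form on the \emph{base} $\R^{k+1}\times\R^{2m}$.
\end{defn}

The metric is smooth at $r=0$ because $h$ is odd in $r$ with $h'(0)=1$, while $a$ and $c$ are even. We call $\{r=0\}$ the \emph{core}, the $x$ and $y$ directions \emph{planar}, and the $z$ direction \emph{vertical}. The origin is $o$, and $c(\rho)$ is the value of $c$ at $r=\rho$. Primes denote derivatives in $r$, and dots denote derivatives in $t$. The notation $\lesssim$ and $\asymp$ hides constants that depend only on the dimension.

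\subsection{Results}

\paragraph{Curvature.} Section~\ref{sec:curvature} gives two explicit twisted metrics, and Theorem~\ref{thm:ricci} shows that both are complete with $\Ric>0$. The first exists on $\R^n$ for every $n\ge6$. It has a twist of relative size $\eps_j$ at the $j$-th scale, and the curvature calculation needs $\sum_j\eps_j^2$ to be small.

\paragraph{Distortion.} Our main result, Theorem~\ref{thm:main} in Section~\ref{sec:distortion}, is that this manifold has no bi-Lipschitz embedding into Hilbert space. An embedding would force $\sum_j\eps_j^{8/5}<\infty$, and the gap between the exponents $8/5$ and $2$ leaves room for a counterexample. So the answer to the question is negative for every $n\ge6$, even if $N=\infty$ is allowed and $D$ may depend on the manifold.

\paragraph{Tight bounds.} The second metric exists on $\R^n$ for $n\ge13$. In Section~\ref{sec:tight} we show that its ball of radius $R$ about $o$ has Euclidean distortion $\asymp(\log R)^{1/4}/\sqrt{\log\log R}$ (Theorem~\ref{thm:tight}). The matching embedding is built from discrete Gaussians. This manifold does not embed into $L_p$ for $1<p<4$, and a version with $n\ge15$ does not embed into $L_1$ (Theorem~\ref{thm:targets}).

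\paragraph{Closed manifolds.} Compactness does not restore a uniform bound. For every $n\ge6$, the manifold $S^{n-3}\times S^3$ has metrics with $\Ric>0$ and arbitrarily large Euclidean distortion (Theorem~\ref{thm:closed} in Section~\ref{sec:closed}).

\medskip
We do not decide the cases $n=3,4,5$, or the targets $L_p$ with $4\le p<\infty$. The case $n=2$ is covered by Zolotov's theorem.

\subsection{Related Work}

The closest positive results are those of Eriksson-Bique and Zolotov described above. Under a Ricci bound, Colding and Naber \cite{CN13} embedded the Reifenberg pieces of noncollapsed limit spaces. The formal conjecture of Eriksson-Bique for Ricci curvature \cite[Conjecture 1--11]{EB18} assumes a lower volume bound. Large balls in our examples collapse when rescaled to unit size, so they do not contradict that conjecture. They show that its volume assumption cannot be dropped. Khot and Naor \cite{KN06} found flat tori with distortion $\Omega(\sqrt n)$. We know of no earlier examples with $\Ric\ge0$ whose distortion is unbounded in a fixed dimension.

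Metrics of positive Ricci curvature with shrinking fibres go back to Nabonnand \cite{Nab80}, and Wei \cite{Wei88} constructed them with nilpotent fibres. Pan and Wei \cite{PW22} observed that such fibres are snowflaked at large scales. A warping function that decreases to a positive limit appears in an example of Kasue and Washio \cite{KW90}. Our second metric is a borderline case of Wei's construction, in which the planar directions shrink only by a bounded factor. Our first metric replaces the group law with a lacunary twist, which is what lowers the dimension to six.

Inequalities that compare vertical and horizontal variation on the Heisenberg group are due to Austin, Naor, and Tessera \cite{ANT13} for Hilbert space, Lafforgue and Naor \cite{LN14} for uniformly convex spaces, and Naor and Young \cite{NY18,NY22} for $L_1$. Proposition~\ref{prop:vertical} extends the Hilbert space inequality to a setting with no group structure. Shortening the centre of the Heisenberg group by a slowly varying factor, in order to separate the exponents $2$ and $4$, is an idea that appears in \cite{NY22}.

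Our bounds parallel the pairing in \cite{CKS20} of a universal variance lower bound (Section 3.2 there, following Bun and Steinke \cite{BS16}) with the discrete Gaussian that meets it. We prove the versions that we need directly. Our lower bound, Lemma~\ref{lem:variance}, is also an elementary uncertainty principle of the kind surveyed in \cite{Fef83}. The function $\Theta$ in Section~\ref{sec:tight} is the classical Zak transform of a Gaussian \cite{Fol89}. Gaussians on lattices were used to embed flat tori by Haviv and Regev \cite{HR13} and by Agarwal, Regev, and Tang \cite{ART20}.

\section{Curvature}\label{sec:curvature}

Throughout, $R_j=256^j$ for $j\ge1$, and $\chi\colon[0,\infty)\to[0,1]$ is a fixed smooth function that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

\begin{defn}[Lacunary Example]\label{defn:lac}
The manifold $\ML$, of dimension $k+4$, has $k\ge2$, $m=1$, $\gamma=1/4$, and
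\[
a=\exp\left((t+100)^{-1/4}\right),\qquad c=e^{-t/4},\qquad \A=A(r,x)\,\dd y,
\]
where
\begin{equation}\label{eq:lac}
A(r,x)=\sum_{j\ge1}\eps_jR_j^{1/4}\,\chi(r/R_j)\sin(\pi x/R_j),\qquad \eps_j=\eps_0\,j^{-5/8}.
\end{equation}
Here $\eps_0\in(0,1)$ is a sufficiently small constant depending on $k$.
\end{defn}

On a compact set, the $j$-th term and each of its derivatives are $O(R_j^{-3/4})$. Hence $A$ is smooth.

\begin{defn}[Heisenberg Example]\label{defn:heis}
Let $\varphi(t)=(t+100)^{-1/2}/\log(t+100)$. The manifold $\MH$, of dimension $k+2m+2$, has $k\ge9$, $m\in\{1,2\}$, $\gamma=1/2$, and
\[
a=\exp\left(1/\log(t+100)\right),\qquad c=e^{-t}\varphi(t),\qquad \A=\langle x,\dd y\rangle .
\]
In this example we set $A(r,x)=x$.
\end{defn}

\begin{thm}[The Examples Have Positive Ricci Curvature]\label{thm:ricci}
Both $\ML$ and $\MH$ are complete and satisfy $\Ric>0$.
\end{thm}

We first bound the Ricci tensor $\Ric_0$ of the metric with $\A=0$, and then account for the twist.

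\subsection{The Untwisted Metric}

Define the decay rates $\mu=-\dot a/a\ge0$ and $\nu=-\dot c/c\ge0$. Put $\sigma=2m\mu+\nu$ and $B=k(1-\gamma)-1-\sigma$.

\begin{lem}\label{lem:untwisted}
For $r>0$, the tensor $e^{2t}\Ric_0$ is diagonal with respect to the radial, spherical, planar, and vertical directions. Its eigenvalues are at least
\begin{align*}
&k\gamma(1-\gamma)-|\dot\sigma|-\sigma-2m\mu^2-\nu^2 &&\text{(radial)},\\
&\gamma(1-\gamma) &&\text{(spherical)},\\
&B\mu-|\dot\mu| &&\text{(planar)},\\
&B\nu-|\dot\nu| &&\text{(vertical)}.
\end{align*}
\end{lem}

\begin{proof}
The metric is a multiply warped product. With $H=kh'/h+2ma'/a+c'/c$, its four Ricci eigenvalues are, in order,
\begin{gather*}
-k\frac{h''}{h}-2m\frac{a''}{a}-\frac{c''}{c},\qquad
-\frac{h''}{h}+(k-1)\frac{1-h'^2}{h^2}-\frac{h'}{h}\left(2m\frac{a'}{a}+\frac{c'}{c}\right),\\
-\left(\frac{a'}{a}\right)'-H\frac{a'}{a},\qquad
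-\left(\frac{c'}{c}\right)'-H\frac{c'}{c}.
\end{gather*}
Let $w=r^2/(1+r^2)\in[0,1)$. Differentiation gives $h'=e^{-\gamma t}(1-\gamma w)\in(0,1]$ and
\[
e^{2t}t'^2=w,\qquad e^{2t}t''=1-2w,\qquad e^{2t}t'\frac{h'}{h}=1-\gamma w,\qquad
-e^{2t}\frac{h''}{h}=\gamma\big(3-(2+\gamma)w\big)\ge\gamma(1-\gamma).
\]
The spherical bound follows, since $a',c'\le0$. Next, $a'/a=-\mu t'$, so
\[
-e^{2t}a''/a=w\dot\mu+(1-2w)\mu-w\mu^2,
\]
and likewise for $c$ and $\nu$. Summing gives the radial bound. Finally, $e^{2t}$ times the planar eigenvalue equals
\[
w\dot\mu+\mu\big(1-2w+k(1-\gamma w)-\sigma w\big)\ge B\mu-|\dot\mu|.
\]
The vertical eigenvalue is the same expression with $\nu$ in place of $\mu$.
\end{proof}

\subsection{Adding the Twist}

Let $\Omega=\dd\A$, and let $|\Omega|^2=\sum_{i<j}\Omega(e_i,e_j)^2$ in an orthonormal frame of the base. Let $E=c^{-1}\partial_z$. We identify a vector $U$ tangent to the base with its lift to the kernel of $\dd z-\A$. O'Neill's formulas \cite[9.36]{Bes87}, for a one-dimensional fibre, take the following standard form.

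\begin{fact}\label{fact:oneill}
With norms and divergence taken in the base,
\begin{gather*}
\Ric(U,U)=\Ric_0(U,U)-\tfrac12c^2|\Omega(U,\cdot)|^2,\qquad
\Ric(E,E)=\Ric_0(E,E)+\tfrac12c^2|\Omega|^2,\\
|\Ric(U,E)|=\tfrac12c^{-2}\left|\dv(c^3\Omega)(U)\right|.
\end{gather*}
\end{fact}

We also record how far a path can travel. Suppose a path of length $\ell$ in either example goes from a core point $(0,x_0,y_0,z_0)$ to a point whose last two coordinates are $y_1,z_1$. Along the path we have $r\le\ell$ and $|x-x_0|\le\ell$. Moreover $\int|\dd y|\le\ell$ and $\int|\dd z-\A|\le\ell/c(\ell)$. Therefore
\begin{equation}\label{eq:travel}
\big|z_1-z_0-\langle A(0,x_0),y_1-y_0\rangle\big|\le\frac{\ell}{c(\ell)}+\ell\cdot\sup_{r\le\ell,\ |x-x_0|\le\ell}|A(r,x)-A(0,x_0)|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ricci}]
By these estimates, all coordinates are bounded on each ball about $o$. So both manifolds are complete. The curvature bounds below stay positive as $r\to0$, and so extend to the core by continuity.

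\emph{The Heisenberg example.} Here $\mu=\varphi^2\le5\cdot10^{-4}$ and $\nu=1-\dot\varphi/\varphi\in[1,1.01]$. Also $|\dot\mu|\le\mu/50$ and $|\dot\nu|\le10^{-4}$. Thus $\sigma\le1.012$, $|\dot\sigma|\le10^{-3}$, and $B\ge2$. The four bounds in Lemma~\ref{lem:untwisted} are at least $0.2$, $0.25$, $1.9\varphi^2$, and $1.9$. The form $\Omega=\sum_i\dd x_i\wedge\dd y_i$ has only planar components, and $h,a,c$ depend only on $r$, so $\dv(c^3\Omega)=0$. By Fact~\ref{fact:oneill}, the only loss in $e^{2t}\Ric$ is in the planar directions. It equals $\varphi^2/(2a^4)\le\varphi^2/2$, so $\Ric>0$.

\emph{The lacunary example.} Here $\mu=\frac14(t+100)^{-5/4}\le10^{-3}$, $|\dot\mu|\le\mu/80$, and $\nu=1/4$. Thus $\sigma\le0.252$ and $B\ge0.248$. The planar bound in Lemma~\ref{lem:untwisted} is at least $\mu/5$, and the other three are at least $1/20$. It suffices to show that
\begin{equation}\label{eq:small}
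e^tc\,|\Omega|+e^{2t}c^{-2}\left|\dv(c^3\Omega)\right|\le\sqrt\mu/10.
\end{equation}
Indeed, for all $s\in\R$, Fact~\ref{fact:oneill} then gives
\[
e^{2t}\Ric(U+sE,U+sE)\ge\left(\frac15-\frac1{200}\right)\mu|U|^2+\frac{s^2}{20}-\frac{\sqrt\mu}{10}|s||U|,
\]
which is positive unless $U$ and $s$ both vanish.

We have $\Omega=A_r\,\dd r\wedge\dd y+A_x\,\dd x\wedge\dd y$. As a vector field, $\dv(c^3\Omega)$ is, up to sign,
\[
\left(h^{-k}a^{-2}\,\partial_r(h^kc^3A_r)+a^{-4}c^3A_{xx}\right)\partial_y .
\]
Both $h'/h$ and $|c'/c|$ are at most $1/r$, and $A_r=0$ for $r\le1$. So the left side of \eqref{eq:small} is
\[
\lesssim e^{3t/4}\left(|A_r|+|A_x|\right)+e^{7t/4}\left(|A_{rr}|+|A_{xx}|\right).
\]
The $j$-th term of \eqref{eq:lac} contributes only when $r\le2R_j$. In that case $R_j\ge e^t/3$ and $j\gtrsim t+100$, so $\eps_j\lesssim\eps_0\sqrt\mu$. Its first derivatives are $O(\eps_jR_j^{-3/4})$ and its second derivatives are $O(\eps_jR_j^{-7/4})$. Summing two geometric series bounds the left side of \eqref{eq:small} by $O(\eps_0\sqrt\mu)$. We fix $\eps_0$ so that this bound is at most $\sqrt\mu/20$.
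\end{proof}

The last estimate was termwise, so it holds for every partial sum of \eqref{eq:lac}. We use this, and the spare factor of two, in Section~\ref{sec:closed}.

\section{Distortion}\label{sec:distortion}

\begin{thm}[Positive Ricci Curvature Does Not Imply Embeddability]\label{thm:main}
For every $n\ge6$, the $n$-dimensional manifold $\ML$ has no bi-Lipschitz embedding into Hilbert space.
\end{thm}

In this section $m=1$. The proof uses only the core, which we identify with $\R^3$ and equip with the distance of the ambient manifold. Write $A(x)=A(0,x)$. The vector fields
\[
X=\partial_x,\qquad Y=\partial_y+A(x)\partial_z
\]
have length at most $2$. Following them around a square of side $R$ changes $z$ by $R\cdot(A(x+R)-A(x))$.

\begin{defn}\label{defn:gap}
Positive numbers $(\tau_j)_{j\ge1}$ form a \emph{gap sequence} for $A$ if, for every $j$,
\begin{enumerate}
\item $\tau_{j+1}/R_{j+1}\ge2\tau_j/R_j$, and
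\item for every $x\in\R$, some $x'\in\{x,x+R_j/2\}$ satisfies $R_j\cdot|A(x'+R_j)-A(x')|\ge\tau_j$.
\end{enumerate}
\end{defn}

\begin{prop}[Vertical Versus Horizontal Variation]\label{prop:vertical}
Let $(\tau_j)$ be a gap sequence for $A$. Every compactly supported Lipschitz map $F$ from $\R^3$ to Hilbert space satisfies
\begin{equation}\label{eq:vertical}
\sum_{j\ge1}\frac1{R_j^2}\int_{\R^3}\|F(x,y,z+\tau_j)-F(x,y,z)\|^2\lesssim\int_{\R^3}\left(\|XF\|^2+\|YF\|^2\right).
\end{equation}
\end{prop}

\subsection{A Variance Lower Bound}

To see the connection with privacy, expand $F$ in a Fourier series in $(y,z)$, with coefficients $u_{\xi,\zeta}(x)$, and fix $\zeta\ne0$. After normalization, the weights $|u_{\xi,\zeta}(x)|^2$ describe a random integer $\xi$ that depends on the input $x$. Regard it as a noisy answer to the query $-\zeta A(x)$. Then $YF$ measures the mean squared error of the answer, and $XF$ bounds how fast its distribution changes with the input. These cannot both be small if nearby inputs have very different true answers. The next lemma makes this precise, one coefficient at a time.

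\begin{lem}\label{lem:variance}
Let $R>0$ and let $V\colon\R\to\R$ be continuous. Suppose that, for every $x$, some $x'\in\{x,x+R/2\}$ satisfies $|V(x'+R)-V(x')|\ge1/R$. Then every compactly supported Lipschitz $u\colon\R\to\mathbb{C}$ satisfies
\[
\|u\|_2\le4R\left(\|\partial_xu\|_2+\|Vu\|_2\right).
\]
\end{lem}

\begin{proof}
Let $G=\{x:|V(x+R)-V(x)|\ge1/R\}$. For $x\in G$ we have $R(|V(x)|+|V(x+R)|)\ge1$, so
\[
\min\{|u(x)|,|u(x+R)|\}\le R\,|Vu|(x)+R\,|Vu|(x+R).
\]
Also, $|u(x)|$ exceeds this minimum by at most $|u(x+R)-u(x)|$. Since $\|u(\cdot+s)-u\|_2\le s\|\partial_xu\|_2$ for $s>0$, we obtain
\[
\|u\|_{L_2(G)}\le R\|\partial_xu\|_2+2R\|Vu\|_2.
\]
A shift by $R/2$ moves $\R\setminus G$ into $G$. Hence $\|u\|_{L_2(\R\setminus G)}\le\|u\|_{L_2(G)}+\frac R2\|\partial_xu\|_2$. Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vertical}]
By summing over an orthonormal basis, we may assume that $F$ is scalar. It suffices to bound the sum over $j\le J$ uniformly in $J$. Choose $\Lambda$ so large that $F$ and its vertical translates by $\tau_1,\dots,\tau_J$ are supported in $\{|y|,|z|<\Lambda/2\}$. On this set, write
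\[
F(x,y,z)=\sum_{\xi,\zeta\in\Z}u_{\xi,\zeta}(x)\,e^{2\pi i(\xi y+\zeta z)/\Lambda}.
\]
Fix $\xi,\zeta$, and put $u=u_{\xi,\zeta}$, $\lambda=2\pi\zeta/\Lambda$, and $V=2\pi\xi/\Lambda+\lambda A$. By Parseval's identity, we need only show that
\begin{equation}\label{eq:mode}
\sum_{j\ge1}\frac{|e^{i\lambda\tau_j}-1|^2}{R_j^2}\cdot\|u\|_2^2\lesssim\|\partial_xu\|_2^2+\|Vu\|_2^2.
\end{equation}
This is trivial when $\lambda=0$. Otherwise let $l$ be the least index with $|\lambda|\tau_l\ge1$. The terms of the sum with $j\ge l$ total at most $4\sum_{j\ge l}R_j^{-2}\lesssim R_l^{-2}$. If $l>1$, the first property of a gap sequence bounds the remaining terms by
\[
\lambda^2\sum_{j<l}\frac{\tau_j^2}{R_j^2}\le\frac43\cdot\frac{\lambda^2\tau_{l-1}^2}{R_{l-1}^2}\lesssim R_l^{-2}.
\]
By the second property, $V$ satisfies the hypothesis of Lemma~\ref{lem:variance} with $R=R_l$. The lemma now gives \eqref{eq:mode}.
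\end{proof}

\subsection{From Variation to Distortion}

Let $\Delta(\tau)$ be the infimum of the distance between two core points that differ only by $\tau$ in the $z$ coordinate. Balls carry the distance of the ambient manifold.

\begin{cor}\label{cor:distortion}
Let $(\tau_j)$ be a gap sequence for $A$. Suppose that $|A(x)|\lesssim|x|^\alpha$ and $c(r)\le r^{-\alpha}$ for some $\alpha>0$. Then, for all $\rho\ge1$,
\[
\sum_{j:\ \tau_j\le\rho^{1+\alpha}}\frac{\Delta(\tau_j)^2}{R_j^2}\lesssim c_2\big(B(o,15\rho)\big)^2.
\]
\end{cor}

\begin{proof}
Let $Q$ be the box $\{|x|,|y|\le2\rho,\ |z|\le4\rho^{1+\alpha}\}$ in the core. Every point of $Q$ is within $14\rho$ of $o$. To reach it, go out to radius $\rho$, adjust $z$, and return, at a total cost of at most $6\rho$. Then adjust $y$, using $A(0)=0$, and finally adjust $x$. Each of these two steps costs at most $4\rho$.

Let $f$ be a noncontracting $D$-Lipschitz map from $B(o,15\rho)$ to Hilbert space with $f(o)=0$. On $Q$ we have $\|f\|\le14\rho D$ and, almost everywhere, $\|Xf\|,\|Yf\|\le2D$. Define
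\[
\psi=\chi(|x|/\rho)\,\chi(|y|/\rho)\,\chi\big(|z|/(2\rho^{1+\alpha})\big),\qquad F=\psi f.
\]
The function $\psi$ is supported in $Q$, where $|A|\lesssim\rho^\alpha$. So $|X\psi|,|Y\psi|\lesssim1/\rho$, and the right side of \eqref{eq:vertical} is $O(D^2\rho^{3+\alpha})$.

Now suppose $\tau_j\le\rho^{1+\alpha}$. If $|x|,|y|\le\rho$ and $|z|\le\rho^{1+\alpha}$, then $\psi=1$ at both $(x,y,z)$ and $(x,y,z+\tau_j)$. Hence the $j$-th integral on the left of \eqref{eq:vertical} is at least $8\rho^{3+\alpha}\Delta(\tau_j)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first check that $\tau_j=\eps_jR_j^{5/4}$ is a gap sequence. The first property holds because $256^{1/4}\cdot2^{-5/8}\ge2$. For the second, consider the contribution of each term of \eqref{eq:lac} to $A(x'+R_j)-A(x')$. Terms of index $l<j$ contribute nothing, since $R_j/R_l$ is an even integer. The term of index $j$ contributes $-2\eps_jR_j^{1/4}\sin(\pi x'/R_j)$. The others contribute at most
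\[
\sum_{l>j}\pi\eps_lR_l^{-3/4}R_j\le\frac{\pi}{63}\,\eps_jR_j^{1/4}
\]
in absolute value. One of the two choices of $x'$ has $|\sin(\pi x'/R_j)|\ge1/\sqrt2$, and $\sqrt2-\pi/63\ge1$. This proves the second property.

Next, if $r\le\ell$ and $|x-x_0|\le\ell$, then
\[
|A(r,x)-A(0,x_0)|\lesssim\sum_{j\ge1}R_j^{1/4}\min\{1,\ell/R_j\}\lesssim\ell^{1/4}.
\]
In particular $|A(x)|\lesssim|x|^{1/4}$, so Corollary~\ref{cor:distortion} applies with $\alpha=1/4$. By \eqref{eq:travel}, a path of length $\ell$ between two core points that differ only by $\tau$ in $z$ satisfies $\tau\lesssim\ell(1+\ell)^{1/4}$. Hence $\Delta(\tau)\gtrsim\tau^{4/5}$ for $\tau\ge1$. For all large $j$, this gives
\[
\frac{\Delta(\tau_j)^2}{R_j^2}\gtrsim\eps_j^{8/5}=\frac{\eps_0^{8/5}}{j}.
\]
The harmonic series diverges, so $c_2(B(o,15\rho))\to\infty$ as $\rho\to\infty$.
\end{proof}

\section{Tight Bounds}\label{sec:tight}

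We now turn to $\MH$. Its core is the Heisenberg group $\Heis$, with the product
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+\langle x,y'\rangle).
\]
Left translations preserve $\dd x$, $\dd y$, and $\dd z-\A$, so they act on $\MH$ by isometries.

\begin{thm}[Exact Growth of the Distortion]\label{thm:tight}
In $\MH$ with $m=1$, for all $R\ge20$,
\[
c_2\big(B(o,R)\big)^2\asymp\int_0^{\log R}\varphi(t)\,\dd t\asymp\frac{\sqrt{\log R}}{\log\log R}.
\]
\end{thm}

The second comparison is elementary. We prove the two halves of the first separately.

\begin{proof}[Proof of the lower bound]
By \eqref{eq:travel}, a path of length $\ell$ between core points that differ only by $\tau\ge1$ in $z$ satisfies
\[
\tau\le\frac{\ell}{c(\ell)}+\ell^2\le\frac{2(1+\ell^2)}{\varphi\left(\frac12\log(1+\ell^2)\right)}.
\]
The function $\varphi$ is decreasing and at most $1$. Considering separately the cases $1+\ell^2\le\tau$ and $1+\ell^2>\tau$, we get
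\begin{equation}\label{eq:delta}
\Delta(\tau)^2\ge\tfrac12\,\tau\,\varphi\left(\tfrac12\log\tau\right)-1.
\end{equation}
This argument also applies when $m=2$. For $A(x)=x$, the numbers $\tau_j=R_j^2$ form a gap sequence. Corollary~\ref{cor:distortion} with $\alpha=1$ gives
\[
\sum_{j:\ R_j\le R/15}\left(\tfrac12\varphi(\log R_j)-R_j^{-2}\right)\lesssim c_2\big(B(o,R)\big)^2.
\]
Since $c_2\ge1$ and $\varphi$ is decreasing, the lower bound follows by comparing the sum with an integral.
\end{proof}

\subsection{The Discrete Gaussian Embedding}

For the upper bound we need Fourier coefficients that meet the tradeoff of Lemma~\ref{lem:variance}. We let their squared moduli be proportional to the discrete Gaussian $\mathcal N_\Z(-x,1/(4\pi))$, by setting
\[
\Theta(x,y,z)=2^{1/4}\sum_{\xi\in\Z}e^{-\pi(\xi+x)^2}e^{2\pi i(\xi y+z)}.
\]
This function is invariant under left multiplication by the subgroup $\Z^3$. So it is defined on $\Z^3\backslash\Heis$, which has fundamental domain $[0,1)^3$. For $g\in\Heis$, let $\Phi(g)\in L_2(\Z^3\backslash\Heis)$ be the right translate $g_0\mapsto\Theta(g_0g)$.

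\begin{lem}\label{lem:theta}
If $g^{-1}g'=(x,y,v+xy/2)$, then $\langle\Phi(g'),\Phi(g)\rangle=e^{2\pi iv-\pi(x^2+y^2)/2}$. In particular, $\|\Phi\|=1$, $\|X\Phi\|^2=\|Y\Phi\|^2=\pi$, and $\|\partial_z\Phi\|=2\pi$.
\end{lem}

\begin{proof}
Right translation is a unitary representation, so we may take $g$ to be the identity and $g'=(x,y,z)$. Integrating over $y_0$ and $z_0$ leaves
\[
\sqrt2\int_0^1\sum_{\xi\in\Z}e^{-\pi(\xi+x_0+x)^2-\pi(\xi+x_0)^2}e^{2\pi i(z+(\xi+x_0)y)}\,\dd x_0
=\sqrt2\,e^{2\pi iz}\int_\R e^{-\pi(s+x)^2-\pi s^2+2\pi isy}\,\dd s.
\]
Here the sum and integral combine as in the proof of the Poisson summation formula. The right side equals $e^{2\pi i(z-xy/2)-\pi(x^2+y^2)/2}$. Expanding to second order gives the derivative norms.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:tight}]
For $j\ge0$, let $c_{(j)}=c(2^j)$ and $\lambda_j=2^{-j}c_{(j)}$. From the definition of $c$ and the bounds $1\le\nu\le2$, we have
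\begin{equation}\label{eq:ratios}
\tfrac14\le c_{(j+1)}/c_{(j)}\le\tfrac23,\qquad c(0)\le4c_{(0)},\qquad 4^j\lambda_j\le\varphi(j\log2).
\end{equation}
Define $\Phi_j(x,y,z)=\Phi(\sqrt{\lambda_j}\,x,\sqrt{\lambda_j}\,y,\lambda_jz)$ and $b_j(r)=\min\{2^j,\max\{2^{j+1}-r,0\}\}$. The embedding is
\[
\Psi(r\omega,x,y,z)=\Big(r,\ h(r)\omega,\ x,\ y,\ \big(b_j(r)\Phi_j(x,y,z)\big)_{0\le j\le J}\Big),
\]
where $J=\lceil C\log R\rceil$ for a sufficiently large constant $C$.

\emph{Expansion.} At almost every $r$, at most one $b_j'$ is nonzero. So the radial and spherical derivatives of $\Psi$ are $O(1)$. By Lemma~\ref{lem:theta} and \eqref{eq:ratios},
\[
\|E\Psi\|^2\le4\pi^2\sum_{j:\ 2^{j+1}>r}\frac{c_{(j)}^2}{c(r)^2}\lesssim1,
\qquad
\|X\Psi\|^2,\ \|Y\Psi\|^2\le1+\pi\sum_{j\le J}4^j\lambda_j\lesssim\int_0^{\log R}\varphi.
\]
The fields $X$ and $Y$ are orthogonal and have length at least $1$. Thus the squared Lipschitz constant of $\Psi$ is $O(\int_0^{\log R}\varphi)$.

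\emph{Contraction.} Take $(r\omega,g)$ and $(r'\omega',g')$ in $B(o,R)$ with $r\le r'$, and let $\delta$ be the distance between their images. We join them by a path of length $O(\delta)$. Write $g^{-1}g'=(x,y,v+xy/2)$.

Since $h$ is increasing, $h(r)|\omega-\omega'|\le|h(r)\omega-h(r')\omega'|\le\delta$. So moving from $r\omega$ to $r\omega'$ and then to $r'\omega'$ costs $O(\delta)$. Following the curve $s\mapsto g\cdot(sx,sy,s^2xy/2)$ for $0\le s\le1$ costs at most $2\sqrt{x^2+y^2}\le2\delta$. It remains to change $z$ by $v$.

Let $j_0\ge0$ be least with $2^{j_0}\ge r'$, and let $j\ge j_0$ be least with $\lambda_j|v|\le1/4$. By \eqref{eq:travel} we have $|v|\lesssim R^3$. As $\lambda_j\le4^{-j}$, this ensures $j\le J$. Now $b_j(r)=b_j(r')=2^j$, so Lemma~\ref{lem:theta} gives
\[
\delta^2\ge2\cdot4^j\big(1-\cos(2\pi\lambda_jv)\big)\ge16\cdot4^j\lambda_j^2v^2=16\,c_{(j)}^2v^2.
\]
If $j=j_0$, we move vertically at radius $r'$. By \eqref{eq:ratios} this costs $c(r')|v|\le4c_{(j)}|v|\le\delta$. If $j>j_0$, then $\lambda_j|v|\ge\lambda_{j-1}|v|/8>1/32$, so $2^j\le32c_{(j)}|v|\le8\delta$. In this case we go out to radius $2^j$, move vertically, and return. This costs at most $2^{j+1}+c_{(j)}|v|\lesssim\delta$.
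\end{proof}

\subsection{Other Targets}

\begin{thm}[Other Banach Spaces]\label{thm:targets}
For $m=1$, the manifold $\MH$ has no bi-Lipschitz embedding into any Banach space whose modulus of uniform convexity has power type $q\in[2,4)$. This includes $L_p$ for $1<p<4$. For $m=2$, it has no bi-Lipschitz embedding into $L_1$.
\end{thm}

Here we rely on two published inequalities. Let $\Gamma=\Z^{2m+1}\subset\Heis$ and $Z=(0,0,1)$. Let $S$ consist of the planar coordinate vectors and their inverses, and let $W_N$ be the ball of radius $N$ in the corresponding word metric.

\begin{fact}[\cite{LN14,NY18}]\label{fact:cited}
There is a universal constant $C$ such that the following hold for all integers $N\ge1$. If $m=1$ and $f$ maps $\Gamma$ into a Banach space whose modulus of uniform convexity has power type $q\ge2$, then
\[
\sum_{\tau=1}^{N^2}\sum_{g\in W_N}\frac{\|f(gZ^\tau)-f(g)\|^q}{\tau^{1+q/2}}\le K\sum_{g\in W_{CN}}\sum_{s\in S}\|f(gs)-f(g)\|^q,
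\]
where $K$ depends only on the space and on $q$. If $m=2$ and $f\colon\Gamma\to L_1$, then
\[
\Bigg(\sum_{\tau=1}^{N^2}\frac1{\tau^2}\Big(\sum_{g\in W_N}\|f(gZ^\tau)-f(g)\|_1\Big)^2\Bigg)^{1/2}\le C\sum_{g\in W_{CN}}\sum_{s\in S}\|f(gs)-f(g)\|_1.
\]
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:targets}]
Suppose $f$ is a noncontracting $D$-Lipschitz embedding, and restrict it to $\Gamma$. Then $\|f(gs)-f(g)\|\le2D$ and $\|f(gZ^\tau)-f(g)\|\ge\Delta(\tau)$. Recall that $|W_N|\asymp N^{2m+2}$. Dividing the inequalities of Fact~\ref{fact:cited} by $|W_N|$ and letting $N\to\infty$ shows that
\[
\sum_{\tau\ge1}\Delta(\tau)^q\,\tau^{-1-q/2}<\infty,
\]
where we take $q=2$ in the case of $L_1$. By \eqref{eq:delta}, this implies $\int_0^\infty\varphi^{q/2}<\infty$, which is false for $q<4$.
\end{proof}

\section{Closed Manifolds}\label{sec:closed}

A single closed manifold always has finite Euclidean distortion. We show that positive Ricci curvature gives no uniform bound, even when the diffeomorphism type is fixed.

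\begin{thm}[Unbounded Distortion on a Product of Spheres]\label{thm:closed}
For all $n\ge6$ and $D\ge1$, there is a Riemannian metric on $S^{n-3}\times S^3$ with $\Ric>0$ and Euclidean distortion greater than $D$.
\end{thm}

\begin{proof}
Let $k=n-4$. We modify $\ML$ in three steps, keeping $\Ric>0$ throughout.

\emph{Step 1: localizing the twist.} Let $A_J$ be the sum of the first $J$ terms of \eqref{eq:lac}, and replace $\A$ by
\[
\A_*=\chi(|x|/L)\,\chi(|y|/L)\,A_J\,\dd y.
\]
This form has compact support in the base. The form $A_J\,\dd y$ satisfies \eqref{eq:small} with a factor of two to spare. The cutoff multiplies $\Omega$ and $\dv(c^3\Omega)$ by a number in $[0,1]$, and it adds terms that are $O_J(1/L)$ and vanish for $r>2R_J$. So \eqref{eq:small} holds when $L$ is large, and $\Ric>0$.

\emph{Step 2: closing the core.} For $\kappa\in(0,1)$, let $g_\kappa$ be the round metric of curvature $\kappa$ on $S^2$. Regard the Hopf fibration $S^3\to S^2$ as a principal bundle whose fibre coordinate has period $4\pi\kappa^{-1/4}$. Since $S^2$ has area $4\pi/\kappa$, there is a connection form $\theta_\kappa$ whose curvature is $\kappa^{3/4}$ times the area form. Use normal coordinates $(x,y)$ on $S^2$ to transplant $\A_*$, and give $\R^{k+1}\times S^3$ the metric
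\[
\dd r^2+h^2g_{S^k}+a^2g_\kappa+c^2(\theta_\kappa-\A_*)^2.
\]
Trivialize the bundle by radial parallel transport in these coordinates. As $\kappa\to0$, we have $g_\kappa\to\dd x^2+\dd y^2$ and $\theta_\kappa\to\dd z$ smoothly on compact sets, and no coefficient depends on $z$. So, for small $\kappa$, we have $\Ric>0$ over the support of $\A_*$.

Off that support, $|\Omega|=\kappa^{3/4}/a^2$ and $\dv(c^3\Omega)=0$. Hence the curvature of $S^2$ and Fact~\ref{fact:oneill} add the following amounts to the planar and vertical eigenvalues of $\Ric_0$, and change nothing else:
\begin{equation}\label{eq:gain}
\frac\kappa{a^2}-\frac{\kappa^{3/2}c^2}{2a^4}\ge\frac\kappa8,\qquad\qquad\frac{\kappa^{3/2}c^2}{2a^4}\ge\frac{\kappa^{3/2}c^2}{32}.
\end{equation}
Thus $\Ric>0$ everywhere.

\emph{Step 3: closing the radial direction.} Take $T$ so large that $\A_*$ is supported in $\{t<T\}$. Multiply the rates $\mu$ and $\nu$ by $\chi(t/T)$, and redefine $a$ and $c$ by integrating the new rates from $t=0$. Nothing changes for $t\le T$, and we have $1\le a\le2$ and $e^{-t/4}\le c\le1$ everywhere. For large $T$, the new rates satisfy
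\[
0\le\mu\le10^{-3},\qquad0\le\nu\le1/4,\qquad|\dot\mu|,|\dot\nu|\le10^{-3}.
\]
So the radial and spherical bounds in Lemma~\ref{lem:untwisted} remain positive, and the other two are at least $-10^{-3}$. For $t\ge T$, the gains \eqref{eq:gain}, multiplied by $e^{2t}$, are at least $\kappa e^{2T}/8$ and $\kappa^{3/2}e^{3T/2}/32$. Both exceed $1$ when $T$ is large, so again $\Ric>0$.

For $t\ge2T$, the metric is the product of $\dd r^2+h^2g_{S^k}$ with a fixed metric of positive Ricci curvature on $S^3$. Since $0<h'<1$, we can continue $h$ from a point of this region by an arc $b\sin((r-r_0)/b)$ with the same value and slope, until the arc reaches zero. Smooth the junction while keeping $h''<0$. This caps off the first factor with positive sectional curvature. The result is a metric with $\Ric>0$ on $S^{k+1}\times S^3$.

\emph{The distortion.} The Euclidean distortion of a metric space is the supremum of that of its finite subsets. By Theorem~\ref{thm:main}, some finite set $P$, contained in a ball $B(o,R)$ of $\ML$, has $c_2(P)>4D$. Choose $J$, $L$, $1/\kappa$, and $T$ sufficiently large, in this order. The coordinates above then identify $B(o,4R)$ with a subset of the closed manifold, and they change the lengths of curves in it by a factor of at most $2$.

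Shortest paths in $\ML$ between points of $P$ stay in $B(o,4R)$ and have length at most $2R$. In the closed manifold, a path that starts in $P$ and leaves this set has length at least $3R/2$. So distances in $P$ change by a factor of at most $2$ in either direction, and the closed manifold has Euclidean distortion greater than $D$.
\end{proof}

\end{document}
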